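\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Real}{Re}

\begin{document}

\title[A sharp Fatou theorem under general growth]{A sharp Fatou theorem for quasilinear equations with general growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when all bounded solutions of
\[
\dive\left(g(|Du|)\frac{Du}{|Du|}\right)=0\quad\text{in }\R^N_+,\qquad N\ge2,
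\]
have nontangential limits almost everywhere. Here $g$ is increasing, and the local exponent $p(t)=1+tg'(t)/g(t)$ is assumed to be monotone for large $t$. The necessary and sufficient condition is
\[
\int_1^\infty (p(t)-1)(p(t)-2)^2\,\frac{dt}{t}<\infty.
\]
If it fails, there is a solution with $|u|\le1$ which oscillates between $-1$ and $1$ along almost every vertical line.

Thus Wolff's counterexample for the $p$-Laplacian extends to nearly linear and to exponential growth. We also extend it to the $\infty$-Laplacian. Near the Laplacian, Fatou's theorem persists exactly under a square Dini condition on $p(t)-2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fatou's theorem says that a bounded harmonic function in the half-space $\R^N_+=\{(x,y):x\in\R^{N-1},\ y>0\}$ has a nontangential limit at almost every boundary point. The basic nonlinear test case for this statement is
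\begin{equation}\label{plap}
\dive(|Du|^{p-2}Du)=0\quad\text{in }\R^N_+,\qquad 1<p<\infty.
\end{equation}
For $2<p<\infty$, T. Wolff \cite{W} constructed a bounded solution of \eqref{plap} which has a vertical limit almost nowhere, and J. Lewis \cite{Le} did the same for $1<p<2$. Wolff's method was later used to show that $p$-harmonic measure is not subadditive on null sets (\cite{LMW}). It has been carried over to the disc (\cite{ALV1}), and to flat boundaries of higher codimension and some operators modelled on the $p$-Laplacian (\cite{ALV2}). In the positive direction, limits always exist on a set of positive Hausdorff dimension (\cite{MW,FGMS}).
\medskip

The minimal surface equation behaves differently. Answering a question of Nitsche \cite{N}, Collin and Rosenberg \cite{CR} proved that its solutions in a ball have radial limits, possibly infinite, almost everywhere (see also \cite{ER}). So nonlinearity alone is not an obstruction.
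\medskip

All these equations have the form
\begin{equation}\label{eq}
\dive A(Du)=0,\qquad A(\xi)=g(|\xi|)\frac{\xi}{|\xi|},
\end{equation}
which is the Euler--Lagrange equation of $\int G(|Du|)$, where $G(t)=\int_0^tg$. The results above leave three regimes undecided. The first is nearly linear growth, such as $G(t)=t\log(1+t)$, which occurs in plasticity with logarithmic hardening (\cite{FS}) and lies between the area functional and all powers. The second is almost quadratic growth. The third is growth faster than every power, together with the endpoint $p=\infty$ of Wolff's theorem. We therefore ask:
\medskip

\begin{center}\it For which $g$ does Fatou's theorem hold for \eqref{eq}?\end{center}
\medskip

Throughout the paper we assume that $g\in C([0,\infty))\cap C^1((0,\infty))$, that $g(0)=0$ and $g'>0$, and that
\begin{equation}\label{hyp}
p(t):=1+\frac{tg'(t)}{g(t)}\quad\text{is monotone on $[t_0,\infty)$ for some $t_0\ge1$.}
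\end{equation}
We write $p_\infty\in[1,\infty]$ for the limit of $p(t)$ as $t\to\infty$. No doubling or uniform ellipticity is required.

We prove that, for every $N\ge2$, all bounded solutions of \eqref{eq} in $\R^N_+$ have nontangential limits almost everywhere if and only if
\begin{equation}\label{crit}
\int_1^\infty (p(t)-1)(p(t)-2)^2\,\frac{dt}{t}<\infty.
\end{equation}
Condition \eqref{crit} forces $p_\infty\in\{1,2\}$. Since $\int_1^T(p-1)\,dt/t=\log (g(T)/g(1))$, it holds exactly in the following two cases:
\begin{enumerate}[i)]
\item $g$ is bounded (Theorem \ref{teo_bdd});
\item $\int_1^\infty(p(t)-2)^2\,dt/t<\infty$ (Theorem \ref{teo_dini}).
\end{enumerate}
In every other case there is a bounded solution with a vertical limit almost nowhere (Theorem \ref{teo_neg}). The same is true for the $\infty$-Laplacian (Theorem \ref{teo_inf}).
\medskip

Case i) is the easy one and is close to \cite{CR,ER}: a bounded flux gives a $BV$ bound up to the boundary. In case ii) we normalize the flux at each height and obtain a weighted energy bound, which shows that $u$ is an integrable perturbation of a harmonic function. The condition in ii) resembles the square Dini condition of Fabes, Jerison and Kenig \cite{FJK} for linear equations. Here, however, the coefficients are determined by the unknown gradient, so we cannot choose them when building a counterexample.

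For the counterexamples we follow Wolff in adding faster and faster oscillations to the boundary datum. We reduce his scheme to a one-sided estimate which does not need homogeneity. When $1<p_\infty<2$ this estimate comes from Lewis' result by a blow-up argument, and when $p_\infty>2$ it comes from a barrier of \cite{LMTW}. The two borderline cases need other arguments. For $p_\infty=1$ we compute the exact total variation of a boundary layer. For $p_\infty=2$ the gain at each scale is only of order $(p-2)^2$, so widely separated frequencies are not enough. We construct instead a single supersolution whose frequencies are taken from a fixed geometric progression.
\medskip

Section \ref{sec_prel} contains the notion of solution and a local estimate. Cases i) and ii) are proved in Sections \ref{sec_bdd} and \ref{sec_dini}, and the counterexamples in Section \ref{sec_neg}. Section \ref{sec_final} gives examples and comments on the assumptions.

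\section{Preliminaries and notation}\label{sec_prel}

\begin{defin}\label{def_sol}
Let $\Omega\subset\R^N$ be open. A function $u\in C(\Omega)\cap W^{1,1}_{\rm loc}(\Omega)$ with $g(|Du|)|Du|\in L^1_{\rm loc}(\Omega)$ is a \emph{solution} of \eqref{eq} if $\dive A(Du)=0$ in the sense of distributions. It is a \emph{supersolution} if $\dive A(Du)\le0$.
\end{defin}

The equation is invariant under $u\mapsto u(M\,\cdot)/M$, so bounded solutions can be normalized by $|u|\le1$.

\begin{remark}\label{rem_test}
If $p_\infty<\infty$, there is $q\ge1$ such that
\begin{equation}\label{doub}
g(\Lambda t)\le\Lambda^qg(t)\qquad\text{for all }t,\Lambda\ge1.
\end{equation}
Then $G(t)\le g(t)t\le C(G(t)+1)$. Since $g(t)s\le g(t)t+g(s)s$, mollification shows that every compactly supported $\varphi\in W^{1,1}(\Omega)$ with $G(|D\varphi|)\in L^1(\Omega)$ is an admissible test function.
\end{remark}

The following De Giorgi type lemma turns limits of averages into pointwise limits.

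\begin{lemma}\label{lem_dg}
Let $p_\infty<\infty$ and $d>0$. There is $\theta>0$ with the following property. If $r\le1$ and $u$ is a solution in a ball $B_r$ with $|u|\le2$ and $\fint_{B_r}|u|\le\theta$, then $|u|\le2d$ in $B_{r/2}$.
\end{lemma}

\begin{proof}
Set $r_j=r(1+2^{-j-1})/2$, $k_j=d(2-2^{-j})$ and $E_j=\{u>k_j\}\cap B_{r_j}$. Let $\zeta$ be a cut-off between $B_{r_{j+1}}$ and $B_{r_j}$ with $|D\zeta|\le L:=2^{j+3}/r$, and write $t=|Du|$. We test with $\varphi=(u-k_j)^+\zeta^{q+1}$ and get
\[
\int_{E_j}g(t)t\,\zeta^{q+1}\le C_0L\int_{E_j}g(t)\zeta^q\le\frac12\int_{E_j}g(t)t\,\zeta^{q+1}+CLg(L)|E_j|,
\]
where \eqref{doub} was used on the set $\{t\zeta\le2C_0L\}$. As $t\le L+g(t)t/g(L)$, it follows that $\int|D\varphi|\le CL|E_j|$. By the Sobolev inequality, $Y_j=|E_j|/r^N$ satisfies
\[
Y_{j+1}\le\big(C4^jY_j/d\big)^{\frac N{N-1}},\qquad Y_0\le C\theta/d.
\]
Hence $Y_j\to0$ if $\theta$ is small, that is, $u\le2d$ in $B_{r/2}$. The same applies to $-u$.
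\end{proof}

{\bf Notation.} Points of $\R^N_+$ are written $X=(x,y)$. A nontangential limit at $x_0$ is a limit within every cone $\{|x-x_0|<\alpha y\}$. For a unit vector $\nu$ we put $\varphi_{\nu\nu}=D^2\varphi\,\nu\cdot\nu$. If $\varphi\in C^2$ and $D\varphi\ne0$, then $\dive A(D\varphi)$ is a positive multiple of
\begin{equation}\label{N}
\cN\varphi:=\Delta\varphi+\varepsilon(|D\varphi|)\,\varphi_{\nu\nu},\qquad\text{where }\ \nu=\frac{D\varphi}{|D\varphi|},\quad \varepsilon(t):=p(t)-2.
\end{equation}
If $p_\infty=2$, then by \eqref{hyp} the function $\varepsilon$ does not change sign on $[t_0,\infty)$ and $|\varepsilon|$ is nonincreasing there. Cut-off functions take values in $[0,1]$. The letters $c,C$ stand for positive constants, not necessarily the same at each occurrence.

\section{The case of a bounded flux}\label{sec_bdd}

\begin{theorem}\label{teo_bdd}
Let $g$ be bounded and let $\Omega$ be a bounded Lipschitz domain. Then every bounded supersolution of \eqref{eq} in $\Omega$ belongs to $W^{1,1}(\Omega)$, and every bounded solution has a nontangential limit at $\mathcal H^{N-1}$-a.e. point of $\partial\Omega$. In particular, bounded solutions in $\R^N_+$ have nontangential limits almost everywhere.
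\end{theorem}

\begin{proof}
Let $|u|\le1$. There are cut-offs $\zeta_n\in C^\infty_c(\Omega)$ with $\zeta_n\to1$ pointwise and $\int|D\zeta_n|\le C$. As is done for the $1$-Laplacian in \cite{MOP}, we shift $u$ to obtain a nonpositive test function, here $(u-1)\zeta_n$. This gives
\[
\int_\Omega\zeta_n\,g(|Du|)|Du|\le\int_\Omega(1-u)A(Du)\cdot D\zeta_n\le2C\sup g.
\]
Since $t\le1+g(t)t/g(1)$, we get $u\in W^{1,1}(\Omega)$.

By the trace theorem (\cite[Theorem 3.87]{AFP}), for a.e. $X_0\in\partial\Omega$ there is $\ell$ such that $r^{-N}\int_{\Omega\cap B_r(X_0)}|u-\ell|\to0$ as $r\to0$. If $X\to X_0$ nontangentially, then the average of $|u-\ell|$ over the ball of centre $X$ and radius $\operatorname{dist}(X,\partial\Omega)/2$ tends to zero. When $u$ is a solution, Lemma \ref{lem_dg} yields $u(X)\to\ell$. The last assertion follows by taking cubes for $\Omega$.
\end{proof}

\section{The case of an almost linear flux}\label{sec_dini}

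\begin{theorem}\label{teo_dini}
Assume that $\int_1^\infty\varepsilon(t)^2\,dt/t<\infty$. Then every bounded solution of \eqref{eq} in $\R^N_+$ has a nontangential limit almost everywhere.
\end{theorem}

\begin{remark}
The coefficient $a(t):=g(t)/t$ satisfies $ta'/a=\varepsilon$. Under the assumption of the theorem it may still tend to $0$ or to $\infty$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{teo_dini}]
Let $|u|\le1$ and write $t=|Du|$.
\medskip

{\bf Step 1:} Normalization of the flux.

Fix $y_0<1/2$ so small that $\omega(y):=|\varepsilon(y^{-1/2})|$ is nondecreasing and at most $1/4$ on $(0,2y_0]$. For $0<y\le y_0$ define
\[
b(y)=y^{1/4}+\int_y^{2y_0}\Big(\frac ys\Big)^{1/4}\omega(s)\frac{ds}s,\qquad \lambda(y)=\frac{b(y)}y,\qquad m(y)=\frac1{a(\lambda(y))}.
\]
Then $y^{1/4}\le b\le2$ and $\omega\le2b$. Also $yb'=b/4-\omega$, so $|yb'|\le2b$. Since $\omega\in L^2(dy/y)$, Young's convolution inequality gives
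\begin{equation}\label{bl}
\int_0^{y_0}b\lambda\,dy=\int_0^{y_0}b^2\,\frac{dy}y<\infty.
\end{equation}
We have $\lambda\ge y^{-1/2}$, and therefore $|ym'/m|\le3\omega\le6b$ and
\begin{equation}\label{slow}
\Big|\log\frac{a(\tau)}{a(\lambda)}\Big|\le\omega(y)\Big|\log\frac\tau\lambda\Big|\qquad\text{for }\tau\ge y^{-1/2}.
\end{equation}
Moreover $c\tau^{-1/4}\le a(\tau)\le C\tau^{1/4}$ for $\tau\ge1$, so $m\le Cy^{-1/4}$. In $\{0<y<y_0\}$ we set
\[
V=mA(Du),\qquad F=Du-V,\qquad Q=y\,V\cdot Du=y|V|t,\qquad R=\frac{m'}mV_N.
\]
The equation becomes $\dive V=R$, that is,
\begin{equation}\label{lap}
\Delta u=\dive F+R.
\end{equation}

We claim that for every $\eta>0$
\begin{equation}\label{point}
|F|+y|R|\le|F|+6b|V|\le\eta\,Q+C_\eta\,b\lambda.
\end{equation}
Put $s=t/\lambda$. If $s\ge1$, then \eqref{slow} gives
\[
|V|\le\lambda s^{5/4},\qquad |F|\le2b\lambda\,s^{5/4}\log s,\qquad Q\ge b\lambda\,s^{7/4},
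\]
and \eqref{point} follows. If $s\le1$, then $|V|\le\lambda$ because $g$ is increasing, and it remains to bound $F$. For $y^{-1/2}\le t\le\lambda$, \eqref{slow} gives $|F|\le2b\lambda s^{3/4}|\log s|\le Cb\lambda$. For smaller $t$, both $t$ and $|V|=mg(t)$ are at most their values at $t=y^{-1/2}$. These are at most $Cb\lambda$, by the previous bound and $y^{-1/2}\le b\lambda$. This proves \eqref{point}.
\medskip

{\bf Step 2:} $Q$, $F$ and $yR$ are integrable on bounded subsets of $\{0<y<y_0/2\}$.

Let $\zeta\in C_c^\infty(\{|y|<y_0\})$ be a cut-off. We first replace $u$ by $u(x,y+\delta)$ with $\delta>0$. Then $t$ and $g(t)t$ are integrable on bounded sets. So is $Q$, because $ym$ is bounded, and so are $F$, $V$ and $yR$, by \eqref{bl} and \eqref{point}. Testing with $mu\zeta^3(y-\sigma)^+$ and letting $\sigma\to0$, we find
\[
\int\zeta^3Q=-\int\zeta^3uu_y+\int\zeta^3u\,(F_N-yR)-3\int y\,u\,\zeta^2\,V\cdot D\zeta .
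\]
The first integral on the right is bounded in terms of $\zeta$ alone, since $uu_y=(u^2/2)_y$. To the second we apply \eqref{point}. For the third, we distinguish whether $t\zeta\ge1/\eta$ or not, and obtain for $\eta<1$
\[
y\zeta^2|V|\le\eta\,\zeta^3Q+ym\,\zeta^2g\Big(\frac1{\eta\zeta}\Big)\le\eta\,\zeta^3Q+C_\eta.
\]
Taking $\eta$ small, we get $\int\zeta^3Q\le C$ with $C$ independent of $\delta$. We conclude by Fatou's lemma as $\delta\to0$ and by \eqref{point}.
\medskip

{\bf Step 3:} Averages of $u$ have vertical limits.

Let $\rho\in C_c^\infty(B_1)$ be a radial mollifier, let $\rho_r=r^{-N}\rho(\cdot/r)$, and set $U(X)=(\rho_{y/2}*u)(X)$. The function $\sigma(Z)=\int_{|Z|}^\infty s\rho(s)\,ds$ belongs to $C_c^\infty(B_1)$ and satisfies $\partial_r\rho_r=r\Delta\sigma_r$. By the chain rule, with $r=y/2$,
\[
\Delta U=\Big(\rho_r+r\,\partial_y\sigma_r+\tfrac14\partial_r(r\sigma_r)\Big)*\Delta u=K_r*\Delta u
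\]
for a fixed $K\in C_c^\infty(B_1)$. Hence \eqref{lap} gives
\[
y|\Delta U(X)|\le C\fint_{B_{y/2}(X)}\big(|F|+y|R|\big).
\]
We also have $y|DU|\le C$. By Step 2 and Fubini's theorem, $\int_{\R^N_+} y|\Delta(\zeta U)|<\infty$ for every cut-off $\zeta\in C_c^\infty(\{|y|<y_0/4\})$.

The positive and negative parts of $-\Delta(\zeta U)$ therefore have finite Green potentials $P_+$ and $P_-$ in $\R^N_+$. The function $\zeta U-P_++P_-$ is harmonic, and its modulus is at most $1+P_++P_-$. Since the greatest harmonic minorant of a potential is zero, it is bounded, and the classical Fatou theorem applies to it. By Littlewood's theorem (\cite{Li}; see \cite{D} for higher dimensions), a Green potential tends to zero along almost every vertical line. We conclude that $\ell(x_0)=\lim_{r\to0}U(x_0,r)$ exists for a.e. $x_0$.
\medskip

{\bf Step 4:} Conclusion.

Either $|V|\ge t/2$ or $|F|\ge t/2$, so
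\begin{equation}\label{yt}
y|Du|\le\sqrt{2yQ}+2y|F|.
\end{equation}
By Step 2 and Fubini's theorem, for a.e. $x_0$ the function $y^{1-N}(Q+|F|)$ is integrable on every cone with vertex $(x_0,0)$ truncated at height $y_0/2$. Fix such a point at which $\ell(x_0)$ exists. For $\alpha\ge1$ let $D_r=\{|x-x_0|<\alpha r,\ r/2<y<2r\}$. Then $r\fint_{D_r}(Q+|F|)\to0$ as $r\to0$, so $r\fint_{D_r}|Du|\to0$ by \eqref{yt}. As $U(x_0,r)$ is a weighted average of $u$ over $D_r$, the Poincar\'e inequality yields $\fint_{D_r}|u-\ell(x_0)|\to0$. Since $\alpha$ is arbitrary, Lemma \ref{lem_dg} shows that $\ell(x_0)$ is the nontangential limit of $u$.
\end{proof}

\section{Solutions without boundary limits}\label{sec_neg}

This section is devoted to the following two results.

\begin{theorem}\label{teo_neg}
If \eqref{crit} fails, there is a solution $u$ of \eqref{eq} in $\R^N_+$ such that $|u|\le1$ and
\begin{equation}\label{osc}
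\liminf_{y\to0}u(x,y)=-1,\qquad\limsup_{y\to0}u(x,y)=1\qquad\text{for a.e. }x\in\R^{N-1}.
\end{equation}
\end{theorem}

\begin{theorem}\label{teo_inf}
There is a viscosity solution $u$ of $D^2u\,Du\cdot Du=0$ in $\R^N_+$ which satisfies $|u|\le1$ and \eqref{osc}.
\end{theorem}

It is enough to take $N=2$, since one can add variables on which $u$ does not depend. From now on \eqref{crit} fails; in particular $g$ is unbounded. We put $\T=\R/\mathbb Z$ and $S=\T\times(0,\infty)$, and regard functions on $S$ as periodic functions on $\R^2_+$.

\subsection{The periodic Dirichlet problem}

For $f\in\Lip(\T)$, let $Hf$ be the minimizer of $\mathcal E(v)=\int_SG(|Dv|)$ among the functions with trace $f$ which belong to $W^{1,1}(\T\times(0,R))$ for all $R$. It exists and is unique, because $G$ is superlinear and strictly convex and $f(x)(1-y)^+$ has finite energy.

\begin{lemma}\label{lem_H}
The operator $H$ has the following properties.
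\begin{enumerate}[a)]
\item It is odd and order preserving, and it commutes with horizontal translations and with the addition of constants.
\item $Hf$ is continuous on $\overline S$, and $Hf(\cdot,\cdot+\delta)=H\big(Hf(\cdot,\delta)\big)$ for $\delta>0$.
\item If $\varphi\in C^2$ and $Hf-\varphi$ has a local maximum at a point of $S$ where $D\varphi\neq0$, then $\cN\varphi\ge0$ at that point.
\item If $|f_k|\le1$ and $Hf_k\to u$ locally uniformly in $S$, then $u$ is a solution.
\end{enumerate}
\end{lemma}

\begin{proof}
Order preservation follows from uniqueness and the identity $\mathcal E(\min(v,w))+\mathcal E(\max(v,w))=\mathcal E(v)+\mathcal E(w)$. The rest of a) follows from uniqueness. By a), $Hf$ is Lipschitz in $x$, uniformly in $y$. Since $y\mapsto Hf(\cdot,y)$ is continuous from $[0,\infty)$ to $L^1(\T)$, the function $Hf$ is continuous on $\overline S$. Its restriction to $\{y>\delta\}$ is again a minimizer, which proves b).

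Suppose that c) fails at $X_0$, and put $v=Hf$. Adding $|X-X_0|^4$ and a constant to $\varphi$, we find a small ball $B$ in which $\dive A(D\varphi)<0$ and such that $D=B\cap\{v>\varphi\}$ is nonempty and compactly contained in $B$. By convexity,
\[
\int_D\big(G(|Dv|)-G(|D\varphi|)\big)\ge-\int_D(v-\varphi)\dive A(D\varphi)>0,
\]
which contradicts minimality.

For d), put $u_k=Hf_k$. If $p_\infty<\infty$, then $u_k$ is a solution, by minimality and \eqref{doub}. Testing with $u_k\zeta^{q+1}$, as in Lemma \ref{lem_dg}, bounds $g(|Du_k|)|Du_k|$ in $L^1_{\rm loc}$. If $p_\infty=\infty$, both facts follow from minimality and Lemma \ref{lem_lip} below. In either case $Du_k$ and $A(Du_k)$ are locally equi-integrable. Testing with $(u_k-u_l)\zeta$ gives
\[
\int\zeta\,\big(A(Du_k)-A(Du_l)\big)\cdot(Du_k-Du_l)\le C\sup_{\operatorname{supp}\zeta}|u_k-u_l|\to0 .
\]
As $A$ is continuous and strictly monotone, $Du_k$ converges locally in measure. Vitali's theorem and Fatou's lemma show that $u$ is a solution.
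\end{proof}

The next estimate uses only a)--c), and is obtained by the method of Ishii and Lions \cite{IL}.

\begin{lemma}\label{lem_lip}
If $p_\infty=\infty$, the functions $u=Hf$ with $|f|\le1$ are locally equi-Lipschitz in $S$.
\end{lemma}

\begin{proof}
Let $\overline B_{4r}\subset\R^2_+$ with $r\le1/240$. For $Y\in\overline B_{3r}$ and large $L_0$, the function $L_0|X-Y|^{1/3}$ has $\cN<0$ in $B_r(Y)\setminus\{Y\}$, because $p(t)\ge3$ for large $t$. By c), $|u(X)-u(Y)|\le L_0|X-Y|^{1/3}$ on $\overline B_{3r}$.

Let $\omega(d)=d-d^{5/4}$, so that $1/2\le\omega'\le1$ on $[0,6r]$. Let $K=2/r^2$ and $X_0\in B_r$. It suffices to show that, for $L$ large and independent of $f$ and $X_0$,
\[
u(X)-u(Y)-L\omega(|X-Y|)-K|Y-X_0|^2\le0\qquad\text{on }\overline B_{3r}\times\overline B_{3r}.
\]
Suppose there is a positive maximum at $(X,Y)$, and put $d=|X-Y|$ and $\nu_1=(X-Y)/d$. Then $0<d\le4/L$ and $|Y-X_0|<r$, so both points are interior. Also $K|Y-X_0|^2\le L_0d^{1/3}$. Let $\xi_1=L\omega'(d)\nu_1$, $\xi_2=\xi_1-2K(Y-X_0)$ and $\nu_2=\xi_2/|\xi_2|$. Then $|\nu_1-\nu_2|\le Cd^{1/6}/L$ and $q_i:=p(|\xi_i|)-1\ge2$. Let $\tau_i$ be the rotation of $\nu_i$ by $\pi/2$.

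The theorem on sums (\cite[Theorem 3.2]{CIL}) and c), applied to $\pm u$, give symmetric matrices $M_1,M_2$ such that
\[
M_1\tau_1\cdot\tau_1+q_1M_1\nu_1\cdot\nu_1\ \ge\ 0\ \ge\ M_2\tau_2\cdot\tau_2+q_2M_2\nu_2\cdot\nu_2
\]
and, for all $z,w\in\R^2$,
\[
M_1z\cdot z-M_2w\cdot w\le L\omega''(d)\big((z-w)\cdot\nu_1\big)^2+\frac Ld\big((z-w)\cdot\tau_1\big)^2+(2K+1)(|z|^2+|w|^2).
\]
We take $(z,w)=(\tau_1,\tau_2)$ and $(z,w)=(\sqrt{q_1}\,\nu_1,-\sqrt{q_2}\,\nu_2)$ and add. The result is
\[
0\le(q_1+q_2)\big(C+CL^{-1}d^{-2/3}-cLd^{-3/4}\big),
\]
which is false for large $L$.
\end{proof}

\begin{remark}\label{rem_inf}
For Theorem \ref{teo_inf}, let $Hf$ be instead the absolutely minimizing Lipschitz extension of $f$ to the closed half-plane. By \cite[Theorem 1.4]{PSSW}, for bounded Lipschitz data this extension exists, is unique, and equals the value of the tug-of-war game. In particular it depends monotonically on $f$. It is a viscosity solution of the $\infty$-Laplace equation (\cite{J}), and viscosity solutions are stable under locally uniform limits. Hence Lemma \ref{lem_H} holds with $\cN\varphi=\varphi_{\nu\nu}$. Sections \ref{sub_red} and \ref{sub_super} use nothing else about $H$.
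\end{remark}

\subsection{Reduction to a one-sided estimate}\label{sub_red}

By a) and b), an inequality $Hf_1\le Hf_2+c$ on a horizontal line holds everywhere above that line. Our goal is the following property, which says that the datum can be raised on most of the boundary with little effect inside.

\medskip
\noindent{\bf (P)} \emph{For all $f\in\Lip(\T)$ and $\eta>0$ there is $\tilde f\in\Lip(\T)$ such that}
\[
\tilde f\ge f,\qquad|\{\tilde f<1\}|\le\eta,\qquad H\tilde f\le Hf+\eta\quad\text{in }\{y\ge\eta\}.
\]

\begin{lemma}\label{lem_P}
If {\rm(P)} holds, there is a solution satisfying $|u|\le1$ and \eqref{osc}.
\end{lemma}

\begin{proof}
Let $f_0=0$. Given $f_k$ with $|f_k|\le1$, choose $y_k\in(0,2^{-k})$, smaller than the previous heights, such that $|Hf_k(\cdot,y_k)-f_k|\le2^{-k}$. Apply (P) to $f=(-1)^{k+1}f_k$ with $\eta=y_k$, and put $f_{k+1}=(-1)^{k+1}\min(\tilde f,1)$. Then $|f_{k+1}|\le1$, and $f_{k+1}=(-1)^{k+1}$ outside a set of measure at most $2^{-k}$. Since $f\le\min(\tilde f,1)\le\tilde f$,
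\[
|Hf_{k+1}-Hf_k|\le2^{-k}\qquad\text{in }\{y\ge y_k\}.
\]
Thus $Hf_k$ converges locally uniformly to a solution $u$, and $|u(\cdot,y_k)-f_k|\le3\cdot2^{-k}$. The Borel--Cantelli lemma gives \eqref{osc}.
\end{proof}

When $p_\infty\ne2$ we obtain (P) from a single oscillating profile, as in \cite{W}.

\medskip
\noindent{\bf (W)} \emph{There is $\Phi\in\Lip(\T)$ with $\int_\T\Phi>0$ such that, for all $f,b\in\Lip(\T)$ with $b>0$ and all $\eta>0$, the functions}
\[
v_n=H\big(f+b\,\Phi(n\,\cdot)\big),\qquad n\in\mathbb N,
\]
\emph{satisfy $v_n(\cdot,y_n)\le f+\eta$ for all large $n$, for some sequence $y_n\to0^+$.}

\begin{lemma}\label{lem_W}
Property {\rm(W)} implies {\rm(P)}.
\end{lemma}

\begin{proof}
By (W) and the continuity of $Hf$, we have $\limsup_n\sup_{\{y\ge\eta\}}(v_n-Hf)\le0$ for every $\eta>0$. Replacing $\Phi$ by a small positive multiple, we may assume that $|\Phi|\le1/2$ and $\kappa:=\int_\T\log(1+\Phi)>0$. Put $\psi=\log(1+\Phi)-\kappa$ and
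\[
b_0=\frac\eta2,\qquad b_j=b_{j-1}\big(1+\Phi(n_j\,\cdot)\big),\qquad S_j=\sum_{i\le j}\psi(n_i\,\cdot).
\]
Since $\psi(n\,\cdot)\rightharpoonup0$ in $L^2(\T)$, we can choose $n_j$ successively so large that
\[
H(f+b_j)\le H(f+b_{j-1})+2^{-j-1}\eta\ \text{ in }\{y\ge\eta\},\qquad\|S_j\|_2^2\le\|S_{j-1}\|_2^2+\|\psi\|_2^2+1.
\]
Then $H(f+b_j)\le Hf+\eta$ in $\{y\ge\eta\}$, while $\log b_j=\log b_0+j\kappa+S_j$ tends to $+\infty$ in measure. We take $\tilde f=f+b_j$ with $j$ large.
\end{proof}

We record that, by Lemma \ref{lem_H} a), the functions $v_n$ are uniformly bounded and satisfy
\begin{equation}\label{transl}
\Big|v_n\Big(x+\frac{k+s}n,y\Big)-v_n(x,y)\Big|\le C\Big(\frac{|k|}n+|s|\Big)\qquad\text{for }k\in\mathbb Z,\ s\in\R,
\end{equation}
because their boundary data do.

\subsection{The case $p_\infty>2$ and the $\infty$-Laplacian}\label{sub_super}

Here the profile is a narrow spike, an idea used in \cite{ALV1}, and the barrier is that of \cite{LMTW}.

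\begin{lemma}\label{lem_super}
Property {\rm(W)} holds if $2<p_\infty\le\infty$, and it holds for the $\infty$-Laplacian.
\end{lemma}

\begin{proof}
In polar coordinates let $w_0=r^{-\alpha}\sin\vartheta$, with $1/2<\alpha<1$. In $\R^2_+$ we have $Dw_0\ne0$ and, for $\nu=Dw_0/|Dw_0|$,
\begin{gather*}
\Delta w_0=(\alpha^2-1)\frac{w_0}{r^2},\\
(w_0)_{\nu\nu}=\Big(\alpha(\alpha+1)+\frac{(\alpha^2-1)\cos^2\vartheta}{\alpha^2\sin^2\vartheta+\cos^2\vartheta}\Big)\frac{w_0}{r^2}\ge(\alpha+1)(2\alpha-1)\frac{w_0}{r^2}>0.
\end{gather*}
Fix $p_1\in(2,p_\infty)$ and take $\alpha$ so close to $1$ that $\Delta w_0+(p-2)(w_0)_{\nu\nu}>0$ for all $p\ge p_1$. For the $\infty$-Laplacian any $\alpha\in(1/2,1)$ will do.

Let $w(x,y)=w_0(x,y+\sigma)$, and let $\Psi$ be the $1$-periodic function which equals $w(x,0)$ for $|x|\le1/2$. Then $\Psi\ge w(\cdot,0)$ on $\R$ and $\int_\T\Psi\le C\sigma^{1-\alpha}$. We fix $\sigma\in(0,1)$ so small that $\Phi=\frac12-\Psi$ has positive integral.

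Let $R=4^{1/\alpha}$. On the half-disc of radius $R/n$ centred at $X_k=(k/n,0)$, consider
\[
\varphi(X)=f(k/n)+\frac\eta2+b(k/n)\Big(\frac34-w\big(n(X-X_k)\big)\Big).
\]
The following holds for large $n$, uniformly in $k$. On the diameter, $v_n\le\varphi$ because $\Psi\ge w(\cdot,0)$. On the arc we have $w\le1/4$, so $v_n\le H(f+b/2)\le\varphi$ by the continuity of $H(f+b/2)$. Inside, $|D\varphi|\ge cn$ and hence $\cN\varphi<0$. By Lemma \ref{lem_H} c), $v_n\le\varphi$ in the half-disc. Since $w(x,1-\sigma)\ge4/5$ for $|x|\le1/2$, property (W) holds with $y_n=(1-\sigma)/n$.
\end{proof}

\subsection{The case $1<p_\infty<2$}

We use the following result of Lewis (\cite{Le}; see also \cite[Section 1]{ALV2}). \emph{If $1<p<2$, there is a bounded Lipschitz function $W$ on $\overline S$, $p$-harmonic in $S$, such that $W(\cdot,y)\to0$ uniformly as $y\to\infty$ and $\int_\T W(x,0)\,dx\neq0$.}

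\begin{lemma}\label{lem_sub}
Property {\rm(W)} holds if $1<p_\infty<2$.
\end{lemma}

\begin{proof}
Take $W$ as above for $p=p_\infty$, with the sign chosen so that $\Phi=W(\cdot,0)$ has positive integral. Fix $L$ with $\max b\cdot\max|W(\cdot,L)|\le\eta/2$, and let $y_n=L/n$. If the conclusion fails along a subsequence, there are points $x_n\in\frac1n\mathbb Z$ with $x_n\to\bar x$ such that the functions $U_n(x,y)=v_n(x_n+x/n,\,y/n)$ satisfy
\begin{equation}\label{contra}
\liminf_n\max_{0\le x\le1}U_n(x,L)\ge f(\bar x)+\eta.
\end{equation}
By \eqref{transl}, the $U_n$ are equi-Lipschitz in $x$ and $U_n(x+1,y)-U_n(x,y)\to0$. The functions $\pm U_n$ satisfy Lemma \ref{lem_H} c) with $p(n|D\varphi|)$ in place of $p(|D\varphi|)$. For large $n$ this operator is uniformly elliptic where $|D\varphi|\ge1$.

Let $\phi$ be a mollification of $U_n(\cdot,0)$ at scale $\delta<1$. For $C_1$ large, $\phi(x)+C_1\delta+C_1\delta^{-1}(2y-y^2)$ is a strict supersolution in $\{0<y<1/2\}$ which lies above $U_n$ on the boundary of the strip. The same applies to $-U_n$. Choosing $\delta=\sqrt h$, we get $|U_n(x,h)-U_n(x,0)|\le C\sqrt h$. By Lemma \ref{lem_H} a) and b), it follows that $|U_n(x,y+h)-U_n(x,y)|\le C\sqrt h$ for all $y\ge0$.

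A subsequence therefore converges locally uniformly to a bounded function $U\in C(\overline S)$ with the same boundary values as $\tilde W=f(\bar x)+b(\bar x)W$. The limit is a viscosity solution of the $p_\infty$-Laplace equation with respect to test functions with nonzero gradient, and such functions are $p_\infty$-harmonic (\cite{JLM}).

We test the equations of $U$ and $\tilde W$ with $(U-\tilde W-\delta)^+\min(1,(2-y/R)^+)$ and subtract. Since $|DU|+|D\tilde W|\le C/y$ by the interior gradient estimate, the term containing the derivative of the cut-off is $O(R^{1-p_\infty})$. Letting $R\to\infty$, strict monotonicity gives $U\le\tilde W+\delta$ for every $\delta>0$. This contradicts \eqref{contra}.
\end{proof}

\subsection{The case $p_\infty=1$}

\begin{lemma}\label{lem_one}
Property {\rm(W)} holds if $p_\infty=1$ and $g$ is unbounded.
\end{lemma}

\begin{proof}
Take any nonzero $\Phi\ge0$ in $\Lip(\T)$ which is supported in $(0,1/4)$. As $H$ is order preserving, we may assume that $b$ is constant. Put $I=b\int_\T\Phi$ and $\omega_n=v_n-f(x)$.
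\medskip

{\bf Step 1:} $\limsup_n\int_{\{y<1/n\}}|D\omega_n|\le I$.

For $0<\sigma<1$, the competitor $f(x)(1-y)^++b\Phi(nx)(1-ny/\sigma)^+$ and the inequality $G(t)\le g(t)t$ give
\[
\mathcal E(v_n)\le C+g(Cn/\sigma)(I+C\sigma).
\]
On the other hand $t\le\sigma n+G(t)/g(\sigma n)$ for all $t\ge0$, so
\[
\int_{\{y<1/n\}}|Dv_n|\le\sigma+\frac{C}{g(\sigma n)}+\frac{g(Cn/\sigma)}{g(\sigma n)}(I+C\sigma).
\]
As $n\to\infty$, the second term tends to $0$ because $g$ is unbounded, and the last quotient tends to $1$ because $p_\infty=1$. We then let $\sigma\to0$.
\medskip

{\bf Step 2:} Conclusion.

Let $D_k$ be the half-disc of radius $1/(4n)$ centred at $(k/n,0)$. Integrating along semicircles, we find
\[
\int_{D_k}|D\omega_n|\ge\int_0^{1/(4n)}\big|\omega_n(k/n+r,0)-\omega_n(k/n-r,0)\big|\,dr=\frac In .
\]
So these $n$ half-discs use up all the variation allowed by Step 1. Setting
\[
C_k=\{|x-k/n|<1/(2n),\ 0<y<1/n\}\setminus\overline{D_k},
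\]
we get $\sum_k\int_{C_k}|D\omega_n|\to0$. The sets $C_k$ are similar to a fixed Lipschitz domain, and $\omega_n$ vanishes on $\partial C_k\cap\{y=0\}$. By the Poincar\'e inequality, $n\sum_k\int_{C_k}|\omega_n|\to0$. Hence there are $y_n\in(1/(2n),1/n)$ with $\omega_n(\cdot,y_n)\to0$ in $L^1(\T)$.

Let $\eta<1$. If $\omega_n(x,y_n)>\eta$ at some point, then \eqref{transl} gives $\omega_n(\cdot,y_n)\ge\eta/2$ at all points $x+(k+s)/n$ with $|k|\le c\eta n$ and $|s|\le c\eta$. These form a set of measure at least $c^2\eta^2$, which is impossible for large $n$.
\end{proof}

\subsection{The case $p_\infty=2$}

Now $\int^\infty\varepsilon^2\,dt/t=\infty$, so $\varepsilon$ has a fixed strict sign $s=\pm1$ on $[t_0,\infty)$. We begin with the profile which will be used at every scale.

\begin{lemma}\label{lem_block}
There are $h,\chi\in C^\infty(\overline S)$, which are $O(e^{-y})$ together with their derivatives, and positive numbers $\beta$, $\kappa$ and $y_1<y_2$, such that
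\[
\Delta h=0,\qquad Dh\ne0,\qquad\int_\T h(x,0)\,dx=0,\qquad\chi(\cdot,0)\equiv\kappa,
\]
and such that the inequality
\begin{equation}\label{block}
\Delta\chi+s\mu\,h_{\nu\nu}\le-2\beta e^{-y}
\end{equation}
holds for a number $\mu$ and a unit vector $\nu$ in each of the following situations:
\begin{enumerate}[i)]
\item $y\notin[y_1,y_2]$ and $0\le\mu\le4$;
\item $y\in[y_1,y_2]$, $1\le\mu\le4$ and $\big|\nu-Dh/|Dh|\big|\le\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0<\rho<1$ let $z=\rho e^{2\pi i(x+iy)}$, $F=z/(1-z)$ and $h=-s\Real F$. Differentiating with respect to $x+iy$, we get $F'=2\pi iz/(1-z)^2\ne0$ and $F''/(F')^2=z^{-1}-z$. Hence, for $\nu=Dh/|Dh|$,
\[
-s\,h_{\nu\nu}=|F'|^2\Real\frac{F''}{(F')^2}=4\pi^2\frac{|z|(1-|z|^2)\cos2\pi x}{|1-z|^4}=:\psi .
\]
The negative part satisfies $\psi^-\le4\pi^2e^{-2\pi y}$ for every $\rho$. For $\rho=1$, the function $\psi$ is comparable to $y/|X|^4$ near the origin, so $\int_Sy\psi^+=\infty$. By Fatou's lemma we can fix $\rho<1$ with $\int_Sy(4\psi^--\psi^+)<0$.

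Let $\Psi_0=4\psi^--\psi^+$ for $y\in[y_1,y_2]$ and $\Psi_0=4\|D^2h\|$ elsewhere. We take $y_1$ so small and $y_2$ so large that $\int_Sy\Psi_0<0$. In both situations i) and ii),
\[
s\mu h_{\nu\nu}\le\Psi_0+C_1\beta e^{-y},
\]
with $C_1$ depending only on $h$. The function $\Psi_0$ is piecewise continuous and $O(e^{-2\pi y})$. So, for small $\beta$, there is a smooth $\Psi\ge\Psi_0+(C_1+2)\beta e^{-y}$ which equals $(C_1+3)\beta e^{-y}$ for large $y$ and satisfies $\kappa:=-\int_Sy\Psi>0$.

Let $\overline\Psi(y)=\int_\T\Psi(x,y)\,dx$, and let $\chi_1$ be the bounded solution of $-\Delta\chi_1=\Psi-\overline\Psi$ in $S$ with $\chi_1(\cdot,0)=0$. It has zero horizontal means and is harmonic for large $y$, so it decays like $e^{-2\pi y}$. The function
\[
\chi=\chi_1-\int_y^\infty(t-y)\overline\Psi(t)\,dt
\]
satisfies $\Delta\chi=-\Psi$ and $\chi(\cdot,0)=\kappa$, and \eqref{block} follows.
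\end{proof}

\begin{lemma}\label{lem_two}
Property {\rm(P)} holds if $p_\infty=2$ and $\int_1^\infty\varepsilon^2\,dt/t=\infty$.
\end{lemma}

\begin{proof}
Let $f\in\Lip(\T)$ and $0<\eta<1$. It is enough to obtain the last inequality of (P) with $Hf+5\eta$ on the right. Replacing $f$ by a smooth function between $f$ and $f+\eta$, we may assume that $f$ is smooth and aim at $Hf+4\eta$. Let $M=1+\max|f|$.

We choose four parameters in the following order: a large integer $B\ge9$ and a small $\theta\in(0,1)$, both depending only on Lemma \ref{lem_block}; a small $y_0\in(0,1/4)$; and a large integer $k_0$.
\medskip

{\bf Step 1:} The scales and the barrier.

Put $\epsilon_k=|\varepsilon(B^{2k})|$ and $\gamma_k=\epsilon_kB^k$. For large $k$ the sequence $\epsilon_k$ is nonincreasing; it tends to zero, and $\sum\epsilon_k^2=\infty$. Call $k$ \emph{good} if
\[
\epsilon_k\ge1/k\qquad\text{and}\qquad|\varepsilon(B^{k/4})|\le4\epsilon_k.
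\]
The indices violating the first condition contribute a finite amount to $\sum\epsilon_k^2$. A large index violating the second satisfies $\epsilon_k^2\le\epsilon^2_{\lfloor k/8\rfloor}/16$, so such indices contribute at most $C+\frac12\sum_{k\le n}\epsilon_k^2$ to $\sum_{k\le n}\epsilon_k^2$. Hence the sum of $\epsilon_k^2$ over the good indices diverges.

If $l\ge k_0$ is good, then $\epsilon_k\le4\epsilon_l$ for $l/2\le k<l$, and $\epsilon_k\le1\le l\epsilon_l$ for $k_0\le k<l/2$. Therefore
\begin{equation}\label{geom}
\sum_{k_0\le k<l}\gamma_k\le\Big(\frac4{B-1}+2lB^{-l/2}\Big)\gamma_l\le\frac9B\,\gamma_l .
\end{equation}

Let $J$ be any finite set of good indices $k\ge k_0$. None of the constants or parameters below depends on $J$. Define
\[
v=\sum_{k\in J}w_k,\qquad w_k(X)=\theta\epsilon_k\,(h+\epsilon_k\chi)(B^kX),\qquad W=f(x)+\eta e^{v}+2M\Big(\frac y{y_0}\Big)^{1/8}.
\]
For $0<y\le2y_0$ we have $|D^jv|\le Cy^{-j}$ for $j=1,2,3$, and $|v|\le C\epsilon_{k_0}\log(1/y)$. Thus, for large $k_0$,
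\begin{equation}\label{rough}
e^{|v|}\le y^{-1/32},\qquad|D^3W|\le Cy^{-3-1/32}\qquad\text{for }0<y\le2y_0,
\end{equation}
with $C$ independent of $y_0$ and $k_0$.

For $l\in J$, we call $\{y_1\le B^ly\le y_2\}$ the \emph{core} of index $l$. Let $X=(x,y)$ with $0<y<y_0$. A pair $(\tau,\nu)$, with $\nu$ a unit vector, is \emph{admissible at $X$} if $0\le\tau\le|\varepsilon(y^{-1/2})|$ and if, for every $l\in J$ whose core contains $X$,
\[
\tau\ge\epsilon_l\qquad\text{and}\qquad\Big|\nu-\frac{Dh}{|Dh|}(B^lX)\Big|\le\beta .
\]
We then write $\cL\varphi=\Delta\varphi+s\tau\varphi_{\nu\nu}$. We take $y_0$ so small that $y_0^{-1/2}\ge t_0$, and that $\tau\le1/2$ and $\tau\|D^2\chi\|\le\beta e^{-y}$ on $\overline S$ for all $\tau\le|\varepsilon(y_0^{-1/2})|$.
\medskip

{\bf Step 2:} For every pair admissible at $X$,
\begin{equation}\label{super}
\cL W(X)\le-\tfrac1{20}\,y^{-15/8}.
\end{equation}

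Put $T_k=\gamma_k^2e^{-B^ky}$. If $k\in J$ and $y\le B^{-k/2}$, then $\mu=\tau/\epsilon_k\le4$ because $k$ is good. So \eqref{block} applies at $B^kX$, and
\[
\cL w_k=\theta\gamma_k^2\big(\Delta\chi+s\mu h_{\nu\nu}+s\tau\chi_{\nu\nu}\big)(B^kX)\le-\theta\beta T_k.
\]
If $y>B^{-k/2}$, then $|\cL w_k|+T_k\le CB^{2k}e^{-B^{k/2}}$, which is summable. Hence $\cL v\le C-\theta\beta\sum_JT_k$.

Next,
\[
|Dv|\le C\theta\sum_{k\in J}\gamma_ke^{-B^ky}\le C\theta\max_{k\in J}T_k^{1/2}.
\]
Indeed, by \eqref{geom} the sum of the terms with $B^ky\le1$ is bounded by a multiple of the last one. The other terms equal $T_k^{1/2}e^{-B^ky/2}$, and $\sum_{B^ky>1}e^{-B^ky/2}\le C$. For small $\theta$ we obtain
\[
\cL e^v\le e^v\big(\cL v+2|Dv|^2\big)\le Ce^v\le Cy^{-1/32}.
\]
Finally $\cL f\le C$, while the last term of $W$ contributes at most $-\frac7{128}y^{-15/8}$. This gives \eqref{super} if $y_0$ is small.
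\medskip

{\bf Step 3:} The gradient of $W$ in the cores.

Let $X$ be in the core of index $l$. By \eqref{geom} and the monotonicity of $\epsilon_k$,
\[
\Big|\frac{Dv(X)}{\theta\gamma_l}-Dh(B^lX)\Big|\le C\Big(\epsilon_l+\frac1B+\sum_{j\ge1}B^je^{-B^jy_1}\Big),
\]
where $C$ depends only on $h$ and $\chi$. The right-hand side is as small as we wish if $B$ and $k_0$ are large, and $|Dh|\ge c$ on $\{y_1\le y\le y_2\}$. By \eqref{rough} and $1/l\le\epsilon_l\le1$,
\[
c\,l^{-1}B^{31l/32}\le\eta e^v\theta\gamma_l\le CB^{33l/32}.
\]
The gradient of the other two terms of $W$ is at most $C(y_0)B^{7l/8}$. So, for large $k_0$,
\[
y^{-1/2}\le|DW(X)|\le B^{2l},\qquad\Big|\frac{DW}{|DW|}(X)-\frac{Dh}{|Dh|}(B^lX)\Big|\le\beta .
\]
At a point $X$ with $0<y<y_0$ we therefore have one of two alternatives:
\begin{enumerate}[i)]
\item $|DW(X)|\ge y^{-1/2}$, and the pair $\big(|\varepsilon(|DW|)|,\,DW/|DW|\big)$ is admissible;
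\item $|DW(X)|<y^{-1/2}$, the point $X$ lies in no core, and every pair with $0\le\tau\le|\varepsilon(y^{-1/2})|$ is admissible.
\end{enumerate}
\medskip

{\bf Step 4:} If $\tilde f=\min\big(f+\eta e^{v(\cdot,0)},M\big)$, then $u:=H\tilde f\le W$.

The inequality holds for $y=0$. It also holds for $y\ge y_0$, since $u\le M$. If it fails somewhere, $u-W$ attains its maximum at a point $X_0=(x,y)$ with $0<y<y_0$. In alternative i), \eqref{super} says that $\cN W(X_0)<0$, contradicting Lemma \ref{lem_H} c).

In alternative ii) the gradient is too small for our information on $p$. We move to a nearby contact point with a larger gradient, by a quantitative form of an argument of Imbert and Silvestre \cite{IS}. Put
\[
\Lambda=\frac{y^{-15/8}}{200},\qquad\ell=3y^{-1/2}.
\]
Taking $\tau=0$ in \eqref{super}, we see that $D^2W(X_0)$ has a unit eigenvector $\xi$ with eigenvalue $\lambda\le-5\Lambda$. Let $X_1$ be a maximum point of
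\[
u-W-\Lambda|X-X_0|^2+\ell\,|\xi\cdot(X-X_0)|\qquad\text{on }\overline B_{y/2}(X_0).
\]
Comparing with the value at $X_0$, we get $d:=|X_1-X_0|\le\ell/\Lambda=600y^{11/8}$, which is less than $y/2$ if $y_0$ is small. Changing the sign of $\xi$ if necessary, we assume that $\xi\cdot(X_1-X_0)\ge0$. Then $u-\varphi$ has a local maximum at $X_1$, where
\[
\varphi=W+\Lambda|X-X_0|^2-\ell\,\xi\cdot(X-X_0).
\]
By \eqref{rough}, for small $y_0$ we have in $B_{y/2}(X_0)$
\[
|D^3W|\,d^2\le Cy^{-9/32}\le y^{-1/2},\qquad|D^3W|\,d\le Cy^{-53/32}\le\Lambda .
\]
Taylor's formula now gives $\|D^2\varphi(X_1)-D^2W(X_0)\|\le3\Lambda$ and
\[
\xi\cdot D\varphi(X_1)\le|DW(X_0)|+(\lambda+2\Lambda)\,\xi\cdot(X_1-X_0)+y^{-1/2}-\ell\le-y^{-1/2}.
\]
So $|D\varphi(X_1)|\ge y^{-1/2}$, and the pair $\big(|\varepsilon(|D\varphi|)|,\,D\varphi/|D\varphi|\big)$, evaluated at $X_1$, is admissible at $X_0$. By \eqref{super},
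\[
\cN\varphi(X_1)\le\cL W(X_0)+\tfrac52\cdot3\Lambda\le-10\Lambda+\tfrac{15}2\Lambda<0,
\]
which again contradicts Lemma \ref{lem_H} c).
\medskip

{\bf Step 5:} Conclusion.

Choose $y_*\in(0,\eta)$ with $2M(y_*/y_0)^{1/8}\le\eta$ and $f\le Hf(\cdot,y_*)+\eta$. This choice does not depend on $k_0$, so we may assume that $k_0$ is large enough to give $v(\cdot,y_*)\le\log2$. By Step 4, $H\tilde f\le Hf+4\eta$ on the line $y=y_*$, and hence above it.

Finally, let $\Sigma=\sum_J\epsilon_k^2$. On the boundary,
\[
v(x,0)=\theta\kappa\Sigma+\theta\sum_{k\in J}\epsilon_k\,h(B^kx,0).
\]
Since $h(\cdot,0)$ is Lipschitz with mean zero, $\big|\int_\T h(B^kx,0)h(B^lx,0)\,dx\big|\le CB^{-|k-l|}$. So the last sum has $L^2$ norm at most $C\Sigma^{1/2}$. By Chebyshev's inequality, $v(\cdot,0)\ge\theta\kappa\Sigma/2$ outside a set of measure $C/\Sigma$. By Step 1 we can make $\Sigma$ as large as we wish, and then $|\{\tilde f<1\}|\le\eta$. As $\tilde f\ge f$, property (P) follows.
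\end{proof}

\begin{proof}[Proof of Theorems \ref{teo_neg} and \ref{teo_inf}]
If \eqref{crit} fails and $p_\infty\ne2$, then (W) holds by Lemma \ref{lem_super}, \ref{lem_sub} or \ref{lem_one}, and (P) follows from Lemma \ref{lem_W}. If $p_\infty=2$, then (P) is given by Lemma \ref{lem_two}. For the $\infty$-Laplacian, (P) follows from Remark \ref{rem_inf} and Lemmas \ref{lem_super} and \ref{lem_W}. In all cases Lemma \ref{lem_P} provides the solution.
\end{proof}

\section{Examples and final comments}\label{sec_final}

\subsection{Explicit examples}

Each function $g$ below is built from powers, exponentials and logarithms, and satisfies \eqref{hyp}.

\begin{example}
Fatou's theorem holds for $g(t)=t/\sqrt{1+t^2}$. It fails for $G(t)=t\log(1+t)$, and also for $g(t)=\log(1+\log(1+t))$ and any further iterate of the logarithm. Among equations with $p_\infty<2$, it holds only for those with bounded flux.
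\end{example}

\begin{example}
If $G(t)=t^2\log^\alpha(e+t)$ with $\alpha>0$, then $\varepsilon(t)\sim\alpha/\log t$, and Fatou's theorem holds. The threshold appears in the family
\[
g(t)=t\exp\big(\log^\beta(e+t)\big),\qquad0<\beta<1.
\]
Here $\varepsilon(t)\sim\beta\log^{\beta-1}t$, so Fatou's theorem holds if and only if $\beta<1/2$.
\end{example}

\begin{example}
For $\Delta u+\Delta_ru=0$ with $r>1$, Fatou's theorem holds if and only if $r\le2$. It fails for the Euler--Lagrange equation of $\int e^{|Du|^2}$.
\end{example}

\subsection{Solutions are not determined by their boundary limits}

The second half of Wolff's theorem also holds in the setting of Theorems \ref{teo_neg} and \ref{teo_inf}. Start from $f_0=0$, apply (P) to $f_k$ with $\eta=2^{-k-2}$, and put $f_{k+1}=\min(\tilde f,1)$. Then $Hf_k$ increases locally uniformly to a solution $u$ with $0\le u\le1$, and $u\le1/2$ in $\{y\ge1\}$. Since $u\ge Hf_k$, the function $u$ tends to $1$ at every point of $\bigcup_k\{f_k=1\}$, which has full measure. Thus $1-u$ is a bounded nonnegative solution which is not identically zero and has limit zero at almost every boundary point.

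\subsection{The role of the assumptions}

Monotonicity of $p$ is needed only when $p_\infty=2$. In the other cases the proofs use just the existence of the limit $p_\infty$. We have not treated exponents $p(t)$ which keep oscillating at infinity. The counterexamples also use the translation invariance of the half-space, and we have not extended them to curved boundaries.

\end{document}
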